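\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\BL}{\operatorname{BL}}
\newcommand{\hel}{\operatorname{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Near-extremals for Brascamp--Lieb inequalities]{The Brascamp--Lieb Inequalities:\\ Deficit, Structure and Near-Extremals}
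\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to multiplicative constants, how far an arbitrary non-negative input falls short of equality in a Brascamp--Lieb inequality. The only hypothesis is that the Brascamp--Lieb constant is finite. The deficit is comparable to a squared Hellinger distance from an explicit family of product densities, each with one gaussian factor and finitely many arbitrary factors. Sharp stability was previously known for extremisable data and for data whose near-extremisers are all nearly gaussian. Our constants are also dimension-free: a single constant serves for all powers of a given datum, and in particular for Young's inequality on $\R^d$ for all $d$. The proof combines a normal form for the datum, a second variation argument, and an induction along a flag of critical subspaces.
\end{abstract}

\maketitle

\section{Introduction}

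The H\"older, Loomis--Whitney and sharp Young inequalities all belong to the family of Brascamp--Lieb inequalities. We describe this family in the notation of Bennett, Carbery, Christ and Tao \cite{BCCT}.

\begin{definition}[Brascamp--Lieb constant and deficit]
A \emph{datum} $(\B,\p)$ consists of linear maps $B_j:H\to H_j$ between Euclidean spaces and exponents $p_j>0$, for $1\le j\le m$. An \emph{input} is a tuple $\f=(f_j)$ of probability densities on the spaces $H_j$. The \emph{Brascamp--Lieb constant} is
$$\BL(\B,\p):=\sup_{\f}\int_H\prod_{j=1}^m(f_j\circ B_j)^{p_j}.$$
When it is finite, the \emph{deficit} of $\f$ is
$$\delta(\f):=1-\BL(\B,\p)^{-1}\int_H\prod_{j=1}^m(f_j\circ B_j)^{p_j}\in[0,1].$$
An \emph{extremiser} is an input with zero deficit, and the datum is \emph{extremisable} if it has one. Two data are \emph{equivalent} if they differ by invertible linear changes of variable in $H$ and in the $H_j$. The $d$-th \emph{power} of the datum is given by the maps $B_j\otimes I:H\otimes\R^d\to H_j\otimes\R^d$, with the same exponents.
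\end{definition}

Lieb \cite{L} proved that the supremum may be restricted to gaussians. Call a subspace $V\subseteq H$ \emph{critical} if $\dim V=\sum_jp_j\dim B_jV$, and call the datum \emph{simple} if no non-zero proper subspace is critical. The main theorem of \cite{BCCT} is as follows.

\begin{theorem}[{\cite[Theorems 1.13 and 1.15]{BCCT}}]\label{bcct}
The constant $\BL(\B,\p)$ is finite if and only if $H$ is critical and $\dim V\le\sum_jp_j\dim B_jV$ for every subspace $V$. If in addition the datum is simple, then it has a gaussian extremiser.
\end{theorem}

The extremisable data were characterised in \cite{BCCT}, and their extremisers by Valdimarsson \cite{V}; see \cite{CLL} for the rank one case and \cite{Co} for an approach through independence. The next question is which inputs have \emph{small} deficit. We measure closeness by the Hellinger distance
$$\hel(\mu,\nu):=\|\sqrt\mu-\sqrt\nu\|_{L^2}.$$
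Equivalence of data preserves both deficits and Hellinger distances.

Stability was established for H\"older's inequality by Aldaz \cite{Al}, and for Young's inequality by Christ \cite{C1,C2}. Bennett and Christ \cite{BC} showed that near-extremisers are nearly gaussian whenever $\frac12<p_j<1$ for all $j$. The strongest results to date are the following two.
\begin{itemize}
\item Ammari \cite{A} proved that, for extremisable data, every input is within Hellinger distance $C\delta(\f)^{1/2}$ of an extremiser.
\item Ammari and Figalli \cite{AF} proved that, if no two nested critical subspaces differ in dimension by one, then every input is within distance $C\delta(\f)^{1/2}$ of a gaussian input of deficit at most $C\delta(\f)$. They also showed that the hypothesis is necessary, answering a question of Bennett and Tao \cite{BT}.
\end{itemize}
In both results $C$ depends on the datum, and hence on the dimension. Neither applies to a datum which is not extremisable and has non-gaussian near-extremisers. We shall treat every datum with finite constant, obtain an estimate in both directions, and do so with constants that are unchanged on passing to powers.

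To state the result we need some definitions. For $J\subseteq\{1,\dots,m\}$ we write $p(J):=\sum_{j\in J}p_j$.

\begin{definition}[Geometric data and model densities]
A \emph{geometric datum} on $H$ is a family of orthogonal projections $P_j:H\to P_jH\subseteq H$ with $\sum_jp_jP_j=I$. A subspace is \emph{invariant} if every $P_j$ preserves it. As in \cite{V}, the \emph{independent subspaces} are
$$K_S:=\bigcap_{j\in S}P_jH\cap\bigcap_{j\notin S}\ker P_j,\qquad S\subseteq\{1,\dots,m\}.$$
They are mutually orthogonal, and $K_S=\{0\}$ unless $p(S)=1$. The \emph{dependent subspace} is $G:=(\bigoplus_SK_S)^\perp$. We write $\Pi_S$, $\Pi_G$ for the orthogonal projections onto these spaces. The set $\Ex=\Ex(H)$ of \emph{model densities} consists of the products
$$g=\gamma\otimes\bigotimes_Su_S,$$
where $u_S$ is an arbitrary probability density on $K_S$, and $\gamma$ is a gaussian density on $G$ whose covariance commutes with every $P_j$ (the mean is arbitrary).
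\end{definition}

\begin{definition}[Gap]
Let $0<\kappa\le\frac12$. A geometric datum has \emph{gap} $\kappa$ if the restrictions of the $P_j$ to $G$ obey the following conditions.
\begin{itemize}
\item[(G1)] $\sum_{j\in S}p_jP_j\le1-\kappa$ whenever $p(S)=1$.
\item[(G2)] For each linear $\Lambda:G\to G$ there is an $L$ commuting with all the $P_j$ such that $\kappa\|\Lambda-L\|^2\le\sum_jp_j\|P_j\Lambda(I-P_j)\|^2$, in Hilbert--Schmidt norm.
\item[(G3)] $\sum_jp_jP_j\otimes P_j\otimes P_j\le1-\kappa$.
\end{itemize}
\end{definition}

Every geometric datum has some gap, and its powers have the same gap (Lemma \ref{gap}).

\begin{definition}[Layered data]\label{layered}
A datum is \emph{layered}, with $k$ layers and gap $\kappa$, if it has the form $B_j=P_j+N_j:H\to P_jH$ with the following properties. The $P_j$ form a geometric datum with gap $\kappa$. The space $H$ is an orthogonal sum $V_1\oplus\dots\oplus V_k$ of invariant subspaces, each contained in $G$ or in a single $K_S$. The \emph{shears} $N_j$ obey
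$$N_j=P_jN_j(I-P_j),\qquad N_jV_l\subseteq V_1\oplus\dots\oplus V_{l-1},$$
together with the normalisations
\begin{itemize}
\item[(N1)] $\sum_jp_j\Pi_GN_j=0$ and $\sum_jp_jN_j\Pi_G=0$;
\item[(N2)] $\Pi_{S'}N_j\Pi_S=0$ whenever $S\neq S'$, $p(S)=p(S')=1$ and $j=\min(S'\setminus S)$.
\end{itemize}
\end{definition}

Powers of a layered datum are layered, with the same $k$ and $\kappa$. Restricting attention to layered data costs nothing.

\begin{proposition}[Normal form]\label{normal}
Every datum with finite Brascamp--Lieb constant is equivalent to a layered datum.
\end{proposition}

For a density $\mu$ we write $T\mu$ for its push-forward under a linear surjection $T$, and $\mu+v$ for its translate $\mu(\cdot-v)$. Given a layered datum, an input $\f$ and $g\in\Ex$, we set
$$D(\f,g):=\sum_{j=1}^m\E\,\hel(f_j,\;P_jg+N_jX)^2,$$
where $X$ is a random vector with density $g$. Thus $D(\f,g)$ is small when each $f_j$ is close to a translate of the marginal $P_jg$, and this marginal is nearly invariant under the random translations produced by the shear. We can now state our main result.

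\begin{theorem}[Size of the deficit]\label{main}
Let $(\B,\p)$ be a layered datum with $k$ layers and gap $\kappa$. There is a constant $C$, depending only on $\p$, $k$ and $\kappa$, such that every input $\f$ obeys
$$C^{-1}\delta(\f)\le\inf_{g\in\Ex}D(\f,g)\le C\delta(\f).$$
\end{theorem}

Since the estimate is two-sided, neither the exponent nor the distance can be improved. We record three consequences.

\begin{corollary}[Arbitrary data]\label{cor-all}
Let $\BL(\B,\p)$ be finite. There are a linear decomposition $H=G\oplus\bigoplus_SK_S$ and a constant $C$ with the following property. For every $d\ge1$ and every input $\f$ for the $d$-th power of the datum,
$$\inf_g\Big(\sum_j\hel\big(f_j,(B_j\otimes I)g\big)^2+\delta\big(((B_j\otimes I)g)_j\big)\Big)\le C\delta(\f),$$
where $g$ ranges over products of a gaussian density on $G\otimes\R^d$ with arbitrary densities on the spaces $K_S\otimes\R^d$.
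\end{corollary}

Under the hypothesis of \cite{AF} all the $K_S$ vanish, and we obtain the estimate of that paper with a constant independent of $d$.

\begin{corollary}[Extremisable data]\label{cor-ext}
For a geometric datum with gap $\kappa$, the deficit $\delta(\f)$ is comparable to $\inf_{g\in\Ex}\sum_j\hel(f_j,P_jg)^2$, with constants depending only on $\p$ and $\kappa$.
\end{corollary}

The tuples $(P_jg)_j$ are extremisers, and every extremisable datum is equivalent to a geometric one \cite[Theorem 7.13]{BCCT}. So Corollary \ref{cor-ext} is a dimension-free form of the theorem of \cite{A}.

\begin{corollary}[Entropy]\label{cor-ent}
For a layered datum, let $\mu$ be a density on $H$ such that $\Ent\mu:=-\int\mu\log\mu$ and all the $\Ent B_j\mu$ are finite. Then
$$\inf_{g\in\Ex}\hel(\mu,g)^2\le C(\p,k,\kappa)\Big(\sum_jp_j\Ent B_j\mu-\Ent\mu\Big).$$
\end{corollary}

\begin{example}[Sharp Young inequality]
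The maps $x$, $y$, $x-y$ on $\R^d\times\R^d$, with $0<p_j<1$ and $p_1+p_2+p_3=2$, form the $d$-th power of a simple datum on $\R^2$. Hence the deficit in the sharp Young inequality is comparable to the squared Hellinger distance to the gaussian extremisers, with constants depending on $\p$ but not on $d$.
\end{example}

\begin{example}[A mixed datum]
Let $v_1,v_2,v_3\in\R^2$ be unit vectors with sum zero, and let $v_j^\perp$ be their rotations by a right angle. Take $H=\R\times\R^2$, six exponents equal to $\frac13$, and
$$B_j(u,w)=\big(u+\langle v_j^\perp,w\rangle,\langle v_j,w\rangle\big),\qquad B_{j+3}(u,w)=\langle v_j^\perp,w\rangle\qquad(j=1,2,3).$$
This datum is layered, with $V_1=K_{\{1,2,3\}}=\R$ and $V_2=G=\R^2$. By Theorem \ref{main}, up to translations, the near-extremisers are the inputs with $f_j$ close to $u\otimes\gamma$ and $f_{j+3}$ close to $\gamma$ for $j=1,2,3$. Here $\gamma$ is a gaussian on $\R$, and $u$ is any density that is nearly invariant under translation by a sample from $\gamma$. There is no extremiser and near-extremisers need not be nearly gaussian, so neither \cite{A} nor \cite{AF} applies.
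\end{example}

\begin{remark}
The dependence on $\kappa$ cannot be removed. Take $p_j=\frac12$ and the projections onto the axes of $\R^2$ and onto their rotations by an angle $\theta$. If all four $f_j$ equal a fixed even non-gaussian bump function, then $\delta(\f)\to0$ as $\theta\to0$, although all model densities are gaussian for small $\theta>0$. We do not know whether the dependence on $k$ is necessary; our proof loses a constant factor for each layer.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The use of a spectral gap on Hermite polynomials, and of gaussian convolution to pass from a local to a global estimate, follows \cite{A,AF}. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} obtained dimension-free stability for the logarithmic Sobolev inequality by combining a flow with a splitting of the perturbation according to its size; this is the model for Section \ref{geom-sec}. Factorisation through critical subspaces comes from \cite{CLL,BCCT}. That data with finite constant degenerate to geometric data is known \cite{BGT}. The new ingredients are the normalisations (N1) and (N2), the pointwise inequality of Lemma \ref{pointwise}, and the rigidity arguments of Sections \ref{rigid-sec} and \ref{proof-sec}, which control the interaction between layers.
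\end{remark}

{\bf Guide to the paper.} Section \ref{hel-sec} collects facts about the Hellinger distance and proves the first inequality of Theorem \ref{main}. Section \ref{geom-sec} proves the second inequality for a single layer. In Section \ref{normal-sec} we establish the normal form. Section \ref{rigid-sec} studies families of model densities parametrised by a gaussian variable, and Section \ref{proof-sec} carries out the induction on the number of layers.

Throughout, $A\lesssim A'$ means $A\le CA'$ with $C$ depending only on $\p$, $k$ and $\kappa$. We put $p_*:=\min_jp_j$ and $|\p|:=\sum_jp_j$. All densities are probability densities, and the only density on $\{0\}$ is $1$.

\section{The Hellinger distance and the upper bound for the deficit}\label{hel-sec}

The distance $\hel$ is at most $\sqrt2$ on densities. It is invariant under invertible affine maps and does not increase under push-forward, and its square is subadditive over tensor products. From $\mu\le2\nu+2(\sqrt\mu-\sqrt\nu)^2$ we obtain the change of measure inequality
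\begin{equation}\label{change}
\int\Phi\mu\le2\int\Phi\nu+4\hel(\mu,\nu)^2\qquad(0\le\Phi\le2),
\end{equation}
valid for all non-negative integrable $\mu,\nu$.

Suppose $\mu=\mu'(w)\mu_w(u)$ and $\nu=\nu'(w)\nu_w(u)$ are densities on a product space, written in terms of marginal and conditional densities. Applying the triangle inequality with the intermediate density $\mu'(w)\nu_w(u)$ gives
\begin{equation}\label{chain}
\hel(\mu,\nu)^2\asymp\hel(\mu',\nu')^2+\int\hel(\mu_w,\nu_w)^2\mu'(w)\,dw,
\end{equation}
with absolute constants. Finally, if $Y,Z$ are independent and $\Phi\geq 0$, then $\E\Phi(Y,z)\le\E\Phi(Y,Z)$ for some $z$. We refer to the replacement of $Z$ by such a value as \emph{freezing} $Z$.

For gaussians $\gamma=\Nor(a,\Sigma)$ and $\gamma'=\Nor(a',\Sigma')$, a direct computation gives $\hel(\gamma,\gamma')^2=2(1-e^{-\rho})\asymp\min(1,\rho)$, where
\begin{equation}\label{bhatt}
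\rho=\rho(\gamma,\gamma')=\tr\theta(\Sigma^{-1/2}\Sigma'\Sigma^{-1/2})+\tfrac14\langle(\Sigma+\Sigma')^{-1}(a-a'),a-a'\rangle
\end{equation}
and $\theta(t):=\frac12\log\frac{1+t}{2\sqrt t}\ge0$. In particular, centring two gaussians does not increase their distance.

\begin{lemma}[Marginals control gaussians]\label{compare}
Consider a geometric datum with $H=G$, and a set $J$ with $\sum_{j\in J}p_jP_j\ge\kappa$. Let $\gamma,\gamma'\in\Ex$, and let $n_j\in P_jH$ obey $\sum_{j\in J}p_jn_j=0$. Then
$$\hel(\gamma,\gamma')^2\lesssim\sum_{j\in J}\hel(P_j\gamma+n_j,P_j\gamma')^2.$$
\end{lemma}

\begin{proof}
Write \eqref{bhatt} as $\tr\Theta+Q(v)$ with $v=a-a'$. The operator $\Theta\ge0$ and the operator defining the quadratic form $Q$ commute with the $P_j$. Hence
$$\rho(P_j\gamma+n_j,P_j\gamma')=\tr(P_j\Theta)+Q(P_jv)+2Q(v,n_j)+Q(n_j).$$
Multiply by $p_j$ and sum over $J$. The cross terms cancel, and what remains is at least $\kappa\rho(\gamma,\gamma')$. The claim follows on truncating at $1$.
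\end{proof}

Now consider a layered datum. The subspaces $V_1\oplus\dots\oplus V_i$ are critical, and the successive quotients are geometric. Geometric data have constant $1$ \cite[Proposition 2.8]{BCCT}, and the constant is the product of those of a critical subspace and its quotient \cite[Lemma 4.8]{BCCT}. Therefore $\BL(\B,\p)=1$.

Let $g\in\Ex$ and let $X$ have density $g$. From the form of $g$ we see that $P_jX$ and $(I-P_j)X$ are independent, and that
\begin{equation}\label{gprod}
g(x)=\prod_j(P_jg)(P_jx)^{p_j}.
\end{equation}
(For the gaussian factor, use $\sum_jp_j\tr(P_j\log\Sigma)=\log\det\Sigma$.) Since $N_jX$ depends only on $(I-P_j)X$, it follows that
\begin{equation}\label{Dform}
D(\f,g)=\sum_j\hel(g,\Phi_j)^2,\qquad\Phi_j(x):=f_j(B_jx)\,\big((I-P_j)g\big)\big((I-P_j)x\big).
\end{equation}
Each $\Phi_j$ is a density on $H$, and $B_j\Phi_j=f_j$.

\begin{lemma}[Upper bound for the deficit]\label{easy}
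For a layered datum, an input $\f$ and $g\in\Ex$,
$$\delta(\f)\lesssim D(\f,g)\qquad\text{and}\qquad\hel\Big(\prod_j(f_j\circ B_j)^{p_j},g\Big)^2\lesssim D(\f,g).$$
\end{lemma}

\begin{proof}
For $s\in\{\frac12,1\}$ and $r_j\ge0$ we have
$$\prod_jr_j^{2sp_j}\ge1+s\sum_jp_j(r_j^2-1)-C\sum_j(r_j-1)^2$$
with $C=C(\p)$. Indeed, this is Taylor's theorem if $\max_j|r_j-1|\le\frac12$, and otherwise the right-hand side is negative for large $C$.

Take $r_j=(\Phi_j/g)^{1/2}$ on $\{g>0\}$. Both $\int(r_j-1)^2g$ and $1-\int r_j^2g$ are at most $\hel(g,\Phi_j)^2$. Put $F:=\prod_j(f_j\circ B_j)^{p_j}$. By \eqref{gprod}, $F=g\prod_jr_j^{2p_j}$ on $\{g>0\}$. Integrating against $g$, we find that $\int F$ and $\int\sqrt{Fg}$ are both at least $1-O(D(\f,g))$. Since $\int F\le1$, both claims follow.
\end{proof}

\section{The geometric case}\label{geom-sec}

We now prove the second inequality of Theorem \ref{main} when $k=1$, so that $N_j=0$. If $H=K_S$, the inequality of arithmetic and geometric means gives, as in \cite{Al},
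$$1-\delta(\f)\le\int\Big(\sum_{j\in S}p_j\sqrt{f_j}\Big)^2=1-\frac12\sum_{i,j\in S}p_ip_j\hel(f_i,f_j)^2.$$
So we may take $g=f_i$ for any $i\in S$. The other case is the following.

\begin{proposition}[Dimension-free gaussian stability]\label{gaussian}
For a geometric datum with $H=G$ and gap $\kappa$, every input obeys
$$\eta(\f)^2:=\inf_{\gamma\in\Ex}\sum_jp_j\hel(f_j,P_j\gamma)^2\lesssim\delta(\f).$$
\end{proposition}

We need a substitute for Taylor's theorem that remains valid for large perturbations. For $r\in[0,\infty)^m$ put
$$\Psi(r):=\prod_jr_j^{2p_j}-1-\sum_jp_j(r_j^2-1).$$

\begin{lemma}[Pointwise inequality]\label{pointwise}
There are positive constants $\eps_0,c_0,C_0$ and $K\ge1$, depending only on $\p$, such that the following holds for $0<\eps\le\eps_0$. Write $r_j-1=a_j+b_j$, where $a_j$ is the point of $[-\eps,\eps]$ nearest to $r_j-1$, and put $\omega_j:=(1+r_j^2)1_{|r_j-1|>\eps/K}$. Then
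\begin{align*}
\Psi(r)\le{}&2\Big(\sum_jp_ja_j\Big)^2-2\sum_jp_ja_j^2+C_0\eps\sum_ja_j^2\\
&-c_0\sum_jb_j^2+C_0\sum_{J:\,p(J)\ge1}\ \prod_{j\in J}\omega_j^{p_j}.
\end{align*}
\end{lemma}

\begin{proof}
Let $q_0<1$ be the largest value of $p(J)$ below $1$. Take $K:=\max(1,2|\p|/(1-q_0))$ and $\eps_0\le\frac12$. Let $J:=\{j:|r_j-1|>\eps/K\}$ and $q:=p(J)$.

Suppose first that $q\ge1$. We have $1-r_j^2\le2-\frac12(r_j-1)^2$, and $r_j\le2$ for $j\notin J$. Hence
$$\Psi(r)\le C\prod_{j\in J}\omega_j^{p_j}-\frac{p_*}2\sum_jb_j^2.$$
This suffices, since the product is at least $1$ and $|a_j|\le1$.

Now suppose that $q<1$, so that $q\le q_0$. Put $t_j:=1+a_j$, $s_j:=r_j/t_j$ and $T:=\prod_jt_j^{2p_j}$. For $j\notin J$ we have $s_j=1$. The inequality of arithmetic and geometric means, followed by Cauchy--Schwarz, gives
$$\prod_js_j^{2p_j}\le\Big(1+\sum_jp_j(s_j-1)\Big)^2\le1+2\sum_jp_j(s_j-1)+q\sum_jp_j(s_j-1)^2.$$
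As $s_j-1=b_j/t_j$, it follows that
\begin{equation}\label{psidiff}
\Psi(r)-\Psi(t)\le\sum_jp_j\Big(\frac{2b_j(T-t_j^2)}{t_j}-\Big(1-\frac{qT}{t_j^2}\Big)b_j^2\Big).
\end{equation}
By the choice of $K$,
\begin{align*}
\log T&\le2q\log(1+\eps)+2|\p|\eps/K\le2\log(1+\eps),\\
\log T&\ge(2q+2|\p|/K)\log(1-\eps)\ge2\log(1-\eps).
\end{align*}
We have $t_j=1+\eps$ when $b_j>0$, and $t_j=1-\eps$ when $b_j<0$. Therefore $b_j(T-t_j^2)\le0$ in every case. Also $qT/t_j^2\le(1+q_0)/2$ if $\eps_0$ is small. So the right-hand side of \eqref{psidiff} is at most $-c_0\sum_jb_j^2$. Finally, Taylor's theorem gives
$$\Psi(t)=2\Big(\sum_jp_ja_j\Big)^2-2\sum_jp_ja_j^2+O\Big(\eps\sum_ja_j^2\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{gaussian}]
We first assume that $\eta:=\eta(\f)\le\eta_0$, where $\eta_0>0$ is small depending on $\p$ and $\kappa$.

\emph{Step 1: the nearest gaussian.} Along a minimising sequence $\gamma=\Nor(a,\Sigma)$ we eventually have $\int\sqrt{f_j\,P_j\gamma}\ge\frac12$ for each $j$. Square roots of gaussian densities tend weakly to zero in $L^2$ as their parameters leave compact sets. So the parameters of each $P_j\gamma$ stay in a compact set, and so do $a=\sum_jp_jP_ja$ and $\Sigma=\sum_jp_jP_j\Sigma P_j$. The infimum is therefore attained. The substitution $x\mapsto a+\Sigma^{1/2}x$, with the induced substitutions on the spaces $P_jH$, preserves the datum, the deficit and $\Ex$. We may thus assume that the minimiser $\gamma$ is the standard gaussian.

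Norms and expectations now refer to $\gamma$, and $\E_j$ denotes conditional expectation given $P_jx$. Let $r_j:=(f_j/P_j\gamma)^{1/2}\circ P_j$ and $\phi_j:=r_j-1$. Then
$$\E r_j^2=1,\qquad\E\phi_j=-\tfrac12\|\phi_j\|^2,\qquad\sum_jp_j\|\phi_j\|^2=\eta^2,\qquad\E\Psi(r)=-\delta(\f).$$
Let $\mathcal V$ be the span of the constants, the linear functions, and the forms $\langle Lx,x\rangle$ with $L$ symmetric and commuting with the $P_j$. Let $\Pi$ be the orthogonal projection onto $\mathcal V$. Every $\psi\in\mathcal V$ of mean zero is the logarithmic derivative of a curve in $\Ex$ through $\gamma$, and the logarithmic derivative of the $j$-th marginal is then $\E_j\psi$. Minimality gives $\E[\psi\sum_jp_j\phi_j]=0$. Only the constant component remains, so
\begin{equation}\label{orth}
\Big\|\Pi\sum_jp_j\phi_j\Big\|=\tfrac12\eta^2.
\end{equation}

\emph{Step 2: the quadratic terms.} Fix $\eps\le\eps_0$ with $C_0\eps\le\kappa p_*$, and define $a_j,b_j,\omega_j$ as in Lemma \ref{pointwise}. These are functions of $P_jx$. We have $\omega_j\lesssim\phi_j^2$. So $\E\omega_j\lesssim\eta^2$, and the event $\Omega_j:=\{\omega_j>0\}$ has probability $O(\eta^2)$.

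On Hermite polynomials of degree $n$, identified with symmetric $n$-tensors, $\E_j$ acts as $P_j^{\otimes n}$. By (G2) for $n=2$, and by (G3) and $P_j^{\otimes n}\le P_j^{\otimes3}\otimes I$ for $n\ge3$, we have $\sum_jp_j\|\E_j\psi\|^2\le(1-\kappa)\|\psi\|^2$ for all $\psi\perp\mathcal V$. By duality,
$$\Big\|\sum_jp_ja_j\Big\|^2\le(1-\kappa)\sum_jp_j\|a_j\|^2+\Big\|\Pi\sum_jp_ja_j\Big\|^2.$$
Polynomials $\psi$ of degree at most $2$ obey $\|\psi\|_{L^4}\le C\|\psi\|$ with $C$ absolute \cite[Theorem 5.10]{J}. Since $b_j$ is supported in $\Omega_j$, duality and H\"older's inequality give
$$\|\Pi b_j\|\lesssim\|b_j\|\,\mathbb P(\Omega_j)^{1/4}\lesssim\eta^{3/2}.$$
Combining this with \eqref{orth}, we obtain
\begin{equation}\label{quad}
\Big\|\sum_jp_ja_j\Big\|^2\le(1-\kappa)\sum_jp_j\|a_j\|^2+O(\eta^3).
\end{equation}

\emph{Step 3: the product terms.} If $c_j\ge0$ and $\sum_{j\in J}c_jP_j\le I$, then
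$$\E\prod_{j\in J}\omega_j^{c_j}\le\prod_{j\in J}(\E\omega_j)^{c_j}.$$
To see this, complete the family to a geometric datum by diagonalising $I-\sum_{j\in J}c_jP_j$. Then apply the geometric inequality to the functions $\omega_jP_j\gamma$, with standard gaussians in the new positions.

If $p(J)>1$ we take $c_j=p_j$ and obtain $\E\prod_{j\in J}\omega_j^{p_j}\lesssim\eta^{2p(J)}$. If $p(J)=1$, then (G1) allows $c_j=p_j/(1-\kappa)$, and H\"older's inequality gives
$$\E\prod_{j\in J}\omega_j^{p_j}\le\Big(\E\prod_{j\in J}\omega_j^{c_j}\Big)^{1-\kappa}\,\mathbb P\Big(\bigcap_{j\in J}\Omega_j\Big)^\kappa\lesssim\eta^{2+2\kappa}.$$
Inserting these bounds and \eqref{quad} into Lemma \ref{pointwise}, we find
$$\delta(\f)\ge\kappa\sum_jp_j\|a_j\|^2+c_0\sum_j\|b_j\|^2-O(\eta^{2+c})$$
for some $c=c(\p,\kappa)>0$. Since $\phi_j=a_j+b_j$, this gives $\delta(\f)\gtrsim\eta^2$ if $\eta_0$ is small enough.

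\emph{Step 4: heat flow.} Suppose finally that $\eta(\f)>\eta_0$. Let $f_j^t:=f_j*\Nor(0,tI)$. These gaussians form an extremiser, and convolution with an extremiser does not increase the deficit, by Ball's convolution inequality \cite[Lemma 6.1]{BCCT}. So $\delta(\f^t)\le\delta(\f)$.

The function $\eta(\f^t)$ is continuous on $[0,\infty)$. It tends to zero as $t\to\infty$, because $\|f_j^t-\Nor(0,tI)\|_{L^1}\to0$. Hence $\eta(\f^t)=\eta_0$ for some $t$. By the case already treated, $\delta(\f)\gtrsim\eta_0^2$. As $\eta(\f)^2\le2|\p|$, the proof is complete.
\end{proof}

\section{Structural theory I: the normal form}\label{normal-sec}

\begin{lemma}[Existence and inheritance of the gap]\label{gap}
Every geometric datum has a gap $\kappa>0$. Any orthogonal sum of copies of its invariant subspaces has the same gap.
\end{lemma}

\begin{proof}
We work on $G$, which contains no common eigenvector of the $P_j$. If $p(S)=1$, a vector fixed by $\sum_{j\in S}p_jP_j$ lies in $K_S$. This gives (G1) for some $\kappa$.

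Next, the quadratic form of the operator $\Lambda\mapsto\Lambda-\sum_jp_jP_j\Lambda P_j$ is
$$\sum_jp_j\|P_j\Lambda(I-P_j)\|^2=\sum_jp_j\|(I-P_j)\Lambda P_j\|^2.$$
Its kernel is therefore the commutant of the $P_j$, and (G2) says that its non-zero eigenvalues are at least $\kappa$. This holds for some $\kappa$.

For (G3), let $P_j^{(i)}$ denote $P_j$ acting in the $i$-th factor of $G^{\otimes3}$. We have $P_j^{\otimes3}\le P_j^{(i)}$ and $\sum_jp_jP_j^{(i)}=I$. It is thus enough to show that $\sum_jp_jP_j^{\otimes3}$ has no non-zero fixed tensor $t$. Such a tensor obeys $P_j^{(i)}t=P_j^{\otimes3}t$ for all $i$ and $j$. Consequently
$$P_l^{(1)}P_j^{(1)}t=P_j^{(2)}P_l^{(3)}t=P_j^{(1)}P_l^{(1)}t.$$
Regard $t$ as a map from the last two factors to the first. Its range is invariant, since $P_j^{(1)}t=P_j^{(2)}t$, and the $P_j$ commute on it. If the range were non-zero it would contain a common eigenvector. So $t=0$.

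Finally, an invariant subspace is the sum of its intersections with $G$ and the $K_S$. For a sum of copies of invariant subspaces, the three operators just considered are therefore direct sums of restrictions of the original operators. They acquire no new eigenvalues.
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
Choose a maximal flag $\{0\}=U_0\subsetneq\dots\subsetneq U_k=H$ of critical subspaces. Consider the data $U_i/U_{i-1}\to B_jU_i/B_jU_{i-1}$. They obey the conditions of Theorem \ref{bcct}, as one sees by subtracting the identity for $U_{i-1}$, and they are simple by maximality. Each therefore has a gaussian extremiser, and so is equivalent to a geometric datum $(P_j)$ on a space $V_i$ \cite[Proposition 3.6]{BCCT}.

Invariant subspaces of a geometric datum are critical, so $V_i$ has no non-zero proper invariant subspace. In the geometric datum on $\bigoplus_iV_i$, each $V_i$ thus lies either in $G$ or in a single $K_S$.

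The $B_j$ are surjective by Theorem \ref{bcct}. Choosing complements in the flags $(U_i)$ and $(B_jU_i)$, we may assume that $H=\bigoplus_iV_i$, that $H_j=P_jH$, and that $B_j$ is block upper triangular with diagonal part $P_j$. The restriction of $B_j$ to $P_jH$ is then unipotent. After composing with its inverse we have $B_j=P_j+N_j$, with $N_j=P_jN_j(I-P_j)$ strictly upper triangular.

It remains to arrange (N1) and (N2). Write $N_j^{il}:V_l\to V_i$ for the blocks of $N_j$, and call $l-i$ the \emph{order} of the block. Given $L:V_l\to V_i$ with $i<l$, replace $B_j$ by $B_j(I+L)$ and normalise on $P_jH$ as before. This adds $P_jL(I-P_j)$ to $N_j^{il}$, and otherwise changes only blocks of order greater than $l-i$. We may therefore treat the blocks one at a time, in increasing order.

If $V_i$ or $V_l$ lies in $G$, choose $L$ to minimise $\sum_jp_j\|N_j^{il}+P_jL(I-P_j)\|^2$. The condition for a minimum says that the new blocks obey $\sum_jp_jN_j^{il}=0$. If $V_i\subseteq K_{S'}$ and $V_l\subseteq K_S$ with $S\ne S'$, let $j=\min(S'\setminus S)$. Then $P_jL(I-P_j)=L$, and we take $L=-N_j^{il}$.
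\end{proof}

\begin{remark}
One should not impose the symmetric condition (N1) between two independent subspaces. A density on $K_S$ may be concentrated near an arithmetic progression, so near-invariance under translation by $v$ does not imply near-invariance under translation by a fraction of $v$. Condition (N2) involves no such fractions.
\end{remark}

\section{Structural theory II: families over a gaussian base}\label{rigid-sec}

In this section $V$ and $W$ carry geometric data, both denoted $(P_j)$, and $V\oplus W$ has gap $\kappa$. We assume that $W$ is its own dependent subspace. Let $w$ be a random vector in $W$ whose law belongs to $\Ex(W)$. An \emph{intertwiner} is a linear map from $W$ to the dependent subspace of $V$ that commutes with the $P_j$. All families of densities are assumed measurable.

\begin{proposition}[Rigidity]\label{rigid}
Let $A_j:W\to V$ be linear maps with $A_j=P_jA_j(I-P_j)$ and $\sum_jp_jA_j=0$. Let $g_w\in\Ex(V)$ for $w\in W$, and let $F_j(y)$ be densities on $P_jV$ for $y\in P_jW$. Suppose that
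\begin{equation}\label{hyp}
\sum_j\E\,\hel\big(P_jg_w+A_jw,\;F_j(P_jw)\big)^2\le\eta^2,
\end{equation}
where $\eta>0$. Then there are $g\in\Ex(V)$ and an intertwiner $L$ such that
$$\E\,\hel(g_w,g+Lw)^2\lesssim\eta^2.$$
\end{proposition}

After an affine change of variable in $W$ whose linear part commutes with the $P_j$, we may assume that $w$ is a standard gaussian. The hypotheses pass to each tensor factor of $g_w$ on taking marginals, and the conclusions for the factors can be multiplied together. It therefore suffices to treat the case $V=K_S$, and the case where $V$ is its own dependent subspace.

\begin{lemma}[Arbitrary fibres]\label{fourier}
Proposition \ref{rigid} holds when $V=K_S$.
\end{lemma}

\begin{proof}
Here $A_j=0$ for $j\notin S$, and all sums below are over $j\in S$. Let $\phi_\xi(w)$ be the unitary Fourier transform of $\sqrt{g_w}$ at $\xi\in V$. Put $a_j:=A_j^*\xi$, so that $a_j\in\ker P_j\subseteq W$ and $\sum_jp_ja_j=0$. Let $\E_j$ be conditional expectation given $P_jw$, and define
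$$q(\phi):=\sum_jp_jq_j,\qquad q_j:=\|(I-\E_j)(e^{-i\langle a_j,w\rangle}\phi)\|^2,$$
with norms taken in $L^2$ of the gaussian measure. By Plancherel's theorem, \eqref{hyp} implies $\int q(\phi_\xi)\,d\xi\lesssim\eta^2$. We shall show that, uniformly in $\xi$,
\begin{equation}\label{magnetic}
\|\phi-\E\phi\|^2\lesssim q(\phi).
\end{equation}
Granting this, let $w'$ be an independent copy of $w$. Then
$$\E\,\hel(g_w,g_{w'})^2=2\int\|\phi_\xi-\E\phi_\xi\|^2\,d\xi\lesssim\eta^2,$$
and the lemma follows, with $L=0$, by freezing $w'$.

To prove \eqref{magnetic}, normalise $\|\phi\|=1$ and put $\alpha^2:=\sum_jp_j|a_j|^2$. Write $\E_j(e^{-i\langle a_j,w\rangle}\phi)=c_j\chi_j$, where $c_j\ge0$ and $\chi_j$ is a function of $P_jw$ of norm one. Then $q_j=1-c_j^2$. Since $\langle a_j,w\rangle$ is independent of $P_jw$,
$$\|(I-\E_j)\phi\|\le q_j^{1/2}+\|(e^{i\langle a_j,w\rangle}-1)\chi_j\|\le q_j^{1/2}+|a_j|.$$
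By (G1) we have $\sum_jp_jP_j^{\otimes n}\le1-\kappa$ for all $n\ge1$. As $p(S)=1$, expansion in Hermite polynomials gives
$$\kappa\|\phi-\E\phi\|^2\le\sum_jp_j\|(I-\E_j)\phi\|^2\le2q(\phi)+2\alpha^2.$$
Also $\|\phi-\E\phi\|\le1$. So it remains to show that
\begin{equation}\label{alpha}
q(\phi)\gtrsim\alpha^2/(1+\alpha^2).
\end{equation}

Let $\gamma$ be the standard gaussian density on $W$. Let $\nu$ and $\nu_j$ be the squared moduli of the unitary Fourier transforms of $\phi\sqrt\gamma$ and $e^{i\langle a_j,w\rangle}\chi_j\sqrt\gamma$. These are densities on $W$, and
$$\hel(\nu,\nu_j)^2\le\|\phi-e^{i\langle a_j,w\rangle}\chi_j\|^2=2(1-c_j)\le2q_j.$$
Under $\nu_j$, the component of the frequency variable $\zeta$ in $\ker P_j$ has law $\Nor(a_j,\frac14I)$. We exploit the incompatibility of these means with the identity $\sum_jp_j\langle a_j,\zeta\rangle=0$.

Let $\beta(t):=\max(t-t^2/2p_*,-\frac12)$. Whenever $\sum_jp_jt_j=0$ we have
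\begin{equation}\label{beta}
\sum_jp_j\beta(t_j)\le0.
\end{equation}
Indeed, if some $\beta(t_j)$ equals $-\frac12$ this follows from $\beta\le p_*/2$, and otherwise $\beta(t_j)\le t_j$ for all $j$. Moreover, $|\beta(t)|\lesssim|t|$, and so
$$\frac{\beta(t)}{1+\beta(t)}\ge\beta(t)-2\beta(t)^2\ge t-Ct^2.$$
Take $\lambda>0$ and $\beta_j(\zeta):=\beta(\lambda\langle a_j,\zeta\rangle)$. The inequality $2\sqrt{\nu\nu_j}\le(1+\beta_j)\nu+(1+\beta_j)^{-1}\nu_j$ yields
\begin{align*}
\hel(\nu,\nu_j)^2&\ge\int\frac{\beta_j}{1+\beta_j}\,\nu_j-\int\beta_j\,\nu\\
&\ge\lambda|a_j|^2-C\lambda^2\big(|a_j|^4+\tfrac14|a_j|^2\big)-\int\beta_j\,\nu.
\end{align*}
Multiply by $p_j$, sum, and use \eqref{beta}. This gives $2q(\phi)\ge\lambda\alpha^2-C'\lambda^2\alpha^2(1+\alpha^2)$. Choosing $\lambda=1/(2C'(1+\alpha^2))$ proves \eqref{alpha}.
\end{proof}

For the rest of the section $V$ is its own dependent subspace, so that $g_w=\Nor(a(w),\Sigma_w)$.

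\begin{lemma}[Gaussian fibres without shear]\label{noshear}
Proposition \ref{rigid} holds for such $V$ if all the $A_j$ vanish.
\end{lemma}

\begin{proof}
Consider the input $\f$ on $V\oplus W$ for which $f_j$ has the standard gaussian marginal on $P_jW$ and conditional densities $F_j(y)$. By \eqref{gprod}, Fubini's theorem and Lemma \ref{easy},
$$\delta(\f)=\E\,\delta\big((F_j(P_jw))_j\big)\lesssim\eta^2.$$
Proposition \ref{gaussian} provides $\Gamma\in\Ex(V\oplus W)$ with $\hel(f_j,P_j\Gamma)^2\lesssim\eta^2$ for all $j$.

The covariance of $\Gamma$ commutes with the $P_j$. So its conditional density given $w$ has the form $g+Lw$, with $g\in\Ex(V)$ and $L$ an intertwiner. The conditional density of $P_j\Gamma$ given $P_jw$ is then $P_j(g+Lw)$. By \eqref{chain} and \eqref{hyp},
$$\E\,\hel\big(P_jg_w,P_j(g+Lw)\big)^2\lesssim\eta^2$$
for every $j$. Now apply Lemma \ref{compare} with $J=\{1,\dots,m\}$ and $n_j=0$.
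\end{proof}

For random vectors, write $Y\approx Z$ if $\E\min(1,|Y-Z|^2)\lesssim\eta^2$. Such relations may be added, a bounded number at a time, and composed with linear maps of bounded norm. Applying Lemma \ref{noshear} to the family $\Nor(a(w),I)$ and using \eqref{bhatt} gives the following linearity test. (The covariance of the resulting $g$ may be replaced by $I$, because centring does not increase distances.)
\begin{equation}\label{test}
\parbox{0.8\textwidth}{If $P_ja(w)\approx a_j(P_jw)$ for all $j$ and some functions $a_j$, then $a(w)\approx a_0+Lw$ for some $a_0\in V$ and some linear map $L$.}
\end{equation}

\begin{lemma}[Gaussian fibres]
Proposition \ref{rigid} holds for such $V$ and arbitrary $A_j$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small, since the claim is trivial otherwise. Let $w^{(j)}$ be obtained from $w$ by replacing $(I-P_j)w$ with an independent copy. By \eqref{hyp},
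\begin{equation}\label{pair}
\E\,\hel\big(P_jg_w+A_jw,\;P_jg_{w^{(j)}}+A_jw^{(j)}\big)^2\lesssim\eta^2.
\end{equation}

\emph{Step 1: the covariance.} Centre both gaussians in \eqref{pair} and freeze the new copy. This shows that the family $\Nor(0,\Sigma_w)$ obeys the hypothesis of Lemma \ref{noshear}. Applying that lemma and centring again, we obtain $\Sigma_0$, commuting with the $P_j$, such that
$$\E\,\hel\big(\Nor(0,\Sigma_w),\Nor(0,\Sigma_0)\big)^2\lesssim\eta^2.$$
We may therefore replace $\Sigma_w$ by $\Sigma_0$. After applying $\Sigma_0^{-1/2}$, which preserves the conditions on the $A_j$, we may assume that $g_w=\Nor(a(w),I)$. Freezing the new copy in \eqref{pair} then gives functions $a_j$ with
\begin{equation}\label{mean}
P_ja(w)+A_jw\approx a_j(P_jw).
\end{equation}

\emph{Step 2: the mean is nearly affine.} Let $v_1,v_2,v_3\in\R^2$ be unit vectors with sum zero, and let $\mathbf w$ be a standard gaussian in $W\otimes\R^2$. The contractions $w_i:=\langle\mathbf w,v_i\rangle$ are standard gaussians in $W$, and $w_1+w_2+w_3=0$. When we add the three corresponding instances of \eqref{mean}, the shears cancel:
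$$P_j\sum_ia(w_i)\approx\sum_ia_j(P_jw_i).$$
The right-hand side is a function of $(P_j\otimes I)\mathbf w$. By Lemma \ref{gap} we may apply \eqref{test} with base $W\otimes\R^2$. We obtain
$$\sum_ia(w_i)\approx c+L_1w_1+L_2w_2$$
for some vector $c$ and linear maps $L_1,L_2$.

Put $b_1(w):=a(w)-c-L_1w$, $b_2(w):=a(w)-L_2w$ and $b_3:=a$. The vector $\mathbf b:=\frac23\sum_ib_i(w_i)\otimes v_i$ in $V\otimes\R^2$ then obeys
$$\langle\mathbf b,v_i\rangle=b_i(w_i)-\tfrac13\sum_lb_l(w_l)\approx b_i(w_i).$$
This is the hypothesis of \eqref{test} for a different geometric datum on $V\otimes\R^2$ and $W\otimes\R^2$, namely the three projections $I\otimes v_iv_i^*$ with exponents $\frac23$. That datum is a power of a fixed datum on $\R^2$ with no independent subspaces, so its gap is an absolute constant. Hence $\mathbf b\approx\ell(\mathbf w)$ for some affine map $\ell$. Contract with $v_3$ and freeze the component of $\mathbf w$ orthogonal to $v_3$. We conclude that
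$$a(w)\approx a_0+\Lambda w$$
for some $a_0\in V$ and some linear $\Lambda:W\to V$.

\emph{Step 3: the linear part is nearly an intertwiner.} Subtracting the instances of \eqref{mean} at $w$ and $w^{(j)}$ gives $(P_j\Lambda+A_j)(w-w^{(j)})\approx0$. For a standard gaussian $z$ and a linear map $T$,
$$\E\min(1,|Tz|^2)\ge1-\det(I+T^*T)^{-1/2}\gtrsim\min(1,\|T\|^2).$$
Since $\eta$ is small, it follows that $\|P_j\Lambda(I-P_j)+A_j\|^2\lesssim\eta^2$. Now
$$\sum_jp_j\langle P_j\Lambda(I-P_j),A_j\rangle=\Big\langle\Lambda,\sum_jp_jA_j\Big\rangle=0,$$
so $\sum_jp_j\|P_j\Lambda(I-P_j)\|^2\lesssim\eta^2$. By (G2) on $V\oplus W$, there is an intertwiner $L$ with $\E|(\Lambda-L)w|^2=\|\Lambda-L\|^2\lesssim\eta^2$. Thus $a(w)\approx a_0+Lw$, and we take $g=\Nor(a_0,I)$.
\end{proof}

This completes the proof of Proposition \ref{rigid}.

\section{Proof of the main theorem}\label{proof-sec}

\begin{proof}[Proof of Theorem \ref{main}]
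The first inequality is contained in Lemma \ref{easy}. For the second we fix a number $\delta>\delta(\f)$ and construct $g\in\Ex$ with $D(\f,g)\lesssim\delta$. We induct on $k$; the case $k=1$ was settled in Section \ref{geom-sec}. Let $W:=V_k$ and $V:=V_1\oplus\dots\oplus V_{k-1}$. The restriction of the datum to $V$ is layered, with $k-1$ layers and gap $\kappa$.

\emph{Step 1: factorisation.} Let $f_j^W$ be the marginal of $f_j$ on $P_jW$. Let $F_j(y)$ be the conditional density on $P_jV$ given $y\in P_jW$, chosen arbitrarily where $f_j^W(y)=0$. For $w\in W$ define an input $\f^w$ on $V$ by $f_j^w:=F_j(P_jw)-N_jw$, the translate of $F_j(P_jw)$ by $-N_jw$. Fubini's theorem gives the identity
$$\delta(\f)=\delta(\f^W)+\int_W\delta(\f^w)\prod_jf_j^W(P_jw)^{p_j}\,dw.$$
By the case $k=1$ there is $g_W\in\Ex(W)$ with $D(\f^W,g_W)\lesssim\delta$. From now on $w$ is a random vector with density $g_W$. The second part of Lemma \ref{easy}, together with \eqref{change}, shows that $\E\,\delta(\f^w)\lesssim\delta$.

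By the induction hypothesis there are $g_w\in\Ex(V)$ with $D(\f^w,g_w)\lesssim\delta(\f^w)+\delta$. They may be chosen measurably from a countable dense subset of $\Ex(V)$, since \eqref{Dform} shows that $D$ is continuous in its second argument. Given $w$, let $U$ have density $g_w$, and put $X:=U+w$. Then
\begin{equation}\label{key}
\sum_j\E\,\hel\big(F_j(P_jw),\;P_jg_w+N_jX\big)^2\lesssim\delta.
\end{equation}

We claim that there is $g\in\Ex(H)$, with marginal $g_W$ on $W$, whose conditional densities $\tilde g_w$ obey
\begin{equation}\label{claim}
\E\,\hel(g_w,\tilde g_w)^2\lesssim\delta.
\end{equation}
We prove this by descending through the layers of $V$. For $0\le i\le k-1$, let $\pi_i$ be the orthogonal projection of $V$ onto $V_{i+1}\oplus\dots\oplus V_{k-1}$. It commutes with the $P_j$ and sends model densities to model densities. By triangularity, $\pi_{i-1}N_jU=\pi_{i-1}N_j\pi_iU$.

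\emph{Step 2: proof of \eqref{claim} when $W\subseteq G$.} We show, by downward induction on $i$, that there are $g^{(i)}\in\Ex(\pi_iV)$ and an intertwiner $L_i:W\to\pi_iV$ with
\begin{equation}\label{indG}
\E\,\hel(\pi_ig_w,\;g^{(i)}+L_iw)^2\lesssim\delta.
\end{equation}
This is trivial for $i=k-1$. Assume it for some $i\ge1$, and push both densities in \eqref{key} forward by $\pi:=\pi_{i-1}$. The resulting integrand depends only on $w$ and $\pi_iU$.

By \eqref{change} and \eqref{indG}, we may replace $\pi_iU$ by $U'+L_iw$, where $U'$ has density $g^{(i)}$ and is independent of $w$. Freeze $U'$ and absorb the resulting constant translations into the $F_j$. We obtain
$$\sum_j\E\,\hel\big(F_j'(P_jw),\;P_j\pi g_w+A_jw\big)^2\lesssim\delta,\qquad A_jw:=\pi N_j(w+L_iw),$$
for suitable densities $F_j'(y)$. We have $A_j=P_jA_j(I-P_j)$ because $L_i$ commutes with $P_j$. We have $\sum_jp_jA_j=0$ by (N1), because $w+L_iw\in G$. Proposition \ref{rigid} now gives \eqref{indG} with $i-1$ in place of $i$.

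At $i=0$ we take $\tilde g_w:=g^{(0)}+L_0w$. The density $g$ with marginal $g_W$ and these conditional densities lies in $\Ex(H)$, since $L_0$ is an intertwiner.

\emph{Step 3: proof of \eqref{claim} when $W\subseteq K_S$.} Write $V=(V\cap K_S)\oplus R$, and correspondingly $g_w=u_w\otimes r_w$. Write $X=X_S+X_R$ with $X_S\in K_S$ and $X_R\in R$. Given $w$, the vector $X_R$ has density $r_w$ and is independent of $X_S$. We show, by downward induction on $i$, that there is $r^{(i)}\in\Ex(\pi_iR)$ with
\begin{equation}\label{indK}
\E\,\hel(\pi_ir_w,r^{(i)})^2\lesssim\delta.
\end{equation}
Again this is trivial for $i=k-1$. Assume it for some $i\ge1$, and let $\pi:=\pi_{i-1}$.

For $j\notin S$ we have $P_jw=0$ and $P_jg_w=P_jr_w$. Push \eqref{key} forward by $\pi$. By \eqref{change} and \eqref{indK}, we may replace $\pi_iX_R$ by a vector with density $r^{(i)}$ that is independent of $X_S$. Freezing this vector, we obtain fixed densities $F_j'$ with
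$$\E\,\hel\big(F_j',\;P_j\pi r_w+\pi N_jX_S\big)^2\lesssim\delta\qquad(j\notin S).$$
Let $(w',X_S')$ be an independent copy of $(w,X_S)$, and put $n_j:=\pi N_j(X_S-X_S')$. The triangle inequality gives
\begin{equation}\label{twocopies}
\E\,\hel\big(P_j\pi r_w+n_j,\;P_j\pi r_{w'}\big)^2\lesssim\delta\qquad(j\notin S).
\end{equation}

We compare $\pi r_w$ with $\pi r_{w'}$ one tensor factor at a time. For the factor in $K_{S'}$, where $S'\ne S$, take $j=\min(S'\setminus S)$. Then $P_j$ is the identity on $K_{S'}$, and $\Pi_{S'}n_j=0$ by (N2). So \eqref{twocopies} shows that these factors are at mean square distance $O(\delta)$.

For the gaussian factor, note that $N_j$ vanishes on $K_S$ when $j\in S$. Hence (N1) gives $\sum_{j\notin S}p_j\Pi_Gn_j=0$. By (G1) we have $\sum_{j\notin S}p_jP_j\ge\kappa$ on $G$. So Lemma \ref{compare} and \eqref{twocopies} give the same bound for this factor.

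Therefore $\E\,\hel(\pi r_w,\pi r_{w'})^2\lesssim\delta$, and freezing $w'$ closes the induction. At $i=0$ we take $\tilde g_w:=u_w\otimes r^{(0)}$. The resulting $g$ is the product of $r^{(0)}$ with the density of $X_S$, so it lies in $\Ex(H)$.

\emph{Step 4: conclusion.} Let $\tilde X=\tilde U+w$ have density $g$. Since $P_j\tilde X$ and $(I-P_j)\tilde X$ are independent, the conditional density of $P_jg$ given $P_jw$ is $P_j\tilde g_w$. For the same reason, the vector $N_j\tilde X\in P_jV$ is independent of $P_jw$. Hence \eqref{chain} gives
$$D(\f,g)\lesssim D(\f^W,g_W)+\sum_j\E\,\hel\big(F_j(P_jw),\;P_j\tilde g_w+N_j\tilde X\big)^2.$$
By \eqref{claim} and the triangle inequality, we may replace $P_j\tilde g_w$ by $P_jg_w$ at a cost of $O(\delta)$ and a constant factor. By \eqref{claim} and \eqref{change}, we may then replace $\tilde X$ by $X$ at the same cost. What remains is the left-hand side of \eqref{key}. Thus $D(\f,g)\lesssim\delta$, as required.
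\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary \ref{cor-all}, we may assume by Proposition \ref{normal} that the datum is layered. Its powers have the same $\p$, $k$ and $\kappa$, so it is enough to treat a layered datum with constants depending only on these. Given $g\in\Ex$, let $\tilde f_j:=B_jg$. Since $B_j\Phi_j=f_j$, formula \eqref{Dform} gives $\sum_j\hel(f_j,\tilde f_j)^2\le D(\f,g)$. The triangle inequality then gives $D(\tilde\f,g)\le4D(\f,g)$, and so $\delta(\tilde\f)\lesssim D(\f,g)$ by Lemma \ref{easy}. Now take the infimum over $g$ and apply Theorem \ref{main}.

For Corollary \ref{cor-ext}, observe that a geometric datum is layered with $N_j=0$, the layers being $G$ and the non-zero $K_S$. There are at most $2^m+1$ of them.

For Corollary \ref{cor-ent}, let $f_j:=B_j\mu$ and $F:=\prod_j(f_j\circ B_j)^{p_j}$. Using $\log t\ge2(1-t^{-1/2})$, we obtain
$$\sum_jp_j\Ent f_j-\Ent\mu=\int\mu\log\frac\mu F\ge2-2\int\sqrt{\mu F}=\hel(\mu,F)^2+\delta(\f).$$
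By Theorem \ref{main} and Lemma \ref{easy}, $\inf_{g\in\Ex}\hel(F,g)^2\lesssim\delta(\f)$. The triangle inequality completes the proof.
\end{proof}

\end{document}
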